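\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Leafwise scalar curvature without the spin assumption]
{Leafwise scalar curvature and maps to spheres without the spin assumption}
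\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a foliation of rank $q$ on a complete oriented Riemannian
$n$-manifold $M$, with leafwise scalar curvature $k^F$. Let $f:M\to S^n(1)$
be locally constant near infinity and of non-zero degree. We prove that if
$k^F>(q-1)|\dd f|_F|^2$ on the support of $\dd f$, then $\inf(k^F)<0$.
No spin structure is needed. For maps that do not increase leafwise lengths,
this removes the spin assumption from a theorem of Su, Wang and Zhang. For
area decreasing maps we weaken that assumption to one on the universal
covering. The same method shows that a closed manifold carrying a foliation
of positive leafwise scalar curvature admits a Riemannian metric of positive
scalar curvature, which answers a longstanding question.
\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, manifolds are smooth, connected and without boundary.
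A foliated manifold $(M,F)$ is a manifold with a smooth integrable subbundle
$F\subseteq TM$. We write $n=\dim M$ and $q=\mathrm{rk}(F)\geq2$.

\subsection{A nonspin extension of the foliated Llarull theorem}
By Llarull's theorem \cite{Ll}, a closed spin $n$-manifold of scalar curvature
$>n(n-1)$ has no area decreasing map of non-zero degree to the unit sphere
$S^n(1)$. Zhang \cite{Z20} treated complete manifolds, and Su \cite{Su} treated
closed foliated ones. Su, Wang and Zhang \cite{SWZ} then considered both at
once, in the following setting.

Let $(M,F)$ be an oriented foliated manifold with a complete metric $g^{TM}$.
Let $k^F$ be the leafwise scalar curvature of $g^F=g^{TM}|_F$. Let
$f:M\to S^n(1)$ be a smooth map of non-zero degree which is locally constant
outside a compact set. Theorem 1.2 of \cite{SWZ} says that $\inf(k^F)<0$,
provided that $f$ is area decreasing along $F$, that $k^F>q(q-1)$ on
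$\supp(\dd f)$, and that $TM$ or $F$ is spin. This settled Gromov's sharp
foliated twisting conjecture \cite{G4}.

Let $\lambda_1,\dots,\lambda_q$ be the singular values of $\dd f|_F$. Here is
our main result, in which $M$ may be compact or not.

\begin{thm}\label{main}
In the above setting, let $Q_f$ be one of the following functions:
\begin{itemize}
\item[(i)] $Q_f=(q-1)\sum_i\lambda_i^2$, with no condition on $M$ or $F$;
\item[(ii)] $Q_f=\sum_{i\neq j}\lambda_i\lambda_j$, provided that the
pull-back of $TM$ or of $F$ to the universal covering of $M$ is spin.
\end{itemize}
Assume that $k^F\geq Q_f$ on $\supp(\dd f)$, and that every leaf meeting
$\supp(\dd f)$ contains a point where $k^F>Q_f$. Then $\inf(k^F)<0$.
\end{thm}

Case (ii) contains the theorem of Su, Wang and Zhang. Case (i) gives the
length version of Gromov's conjecture for all foliations.

\begin{cor}\label{cor}
In the above setting, with no spin assumption, suppose that
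$|\dd f(Z)|\leq|Z|$ for all $Z\in F$. If $k^F>q(q-1)$ on $\supp(\dd f)$, then
$\inf(k^F)<0$. If $k^F\geq q(q-1)$ on $M$, then there is a leaf on which
$k^F\equiv q(q-1)$ and $f$ is an isometric immersion.
\end{cor}

\begin{proof}
In case (i) of Theorem \ref{main} we have $Q_f\leq q(q-1)$, with equality
only where all $\lambda_i=1$.
\end{proof}

The suspension map $S^q\times\mathbb R\to S^{q+1}$, with leaves
$S^q\times\{t\}$, shows that the constant $q-1$ is optimal and that some
strictness is needed (cf.\ \cite[Remark 1.3]{CS}).

Two recent papers are closest to Theorem \ref{main}. Chen and Su
\cite[Theorems 1.8 and 1.9]{CS} introduced the strictness condition along
leaves. They proved case (ii), and the isometric immersion statement for area
decreasing maps on closed manifolds, when $TM$ or $F$ itself is spin.
G.~Wang, J.~Wang, Xie and Zhu \cite{WWXZ} removed the spin assumption from the
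length versions of the theorems of Llarull and Listing, for $F=TM$ and closed
$M$. Case (i) allows arbitrary foliations and noncompact manifolds.
We do not prove the area version without any spin condition. That problem is
open even for $F=TM$ (see \cite[\S1]{WWXZ}).

\subsection{Two existence results}
It has long been asked whether positive leafwise scalar curvature implies the
existence of a metric of positive scalar curvature on $M$; see
\cite[Remark C14]{MS} and \cite[Remark 0.3]{Z17}. The answer is easily seen to
be yes for Riemannian foliations, and Gromov \cite[p.~193]{G96} outlined an
approach in codimension one. Connes \cite{Co}, Zhang \cite{Z17} and Su and Yi
\cite{SYi} proved that index obstructions vanish. Zhang deduced a positive
answer for simply connected $M$ with $n\geq5$. We answer the question in
general.

\begin{thm}\label{psc}
If $(M,F)$ is a closed foliated manifold and $F$ has a metric with $k^F>0$,
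then $M$ admits a Riemannian metric of positive scalar curvature.
\end{thm}

This follows from a local statement, which also enters the proof of
Theorem~\ref{main}. For a metric $g$ of scalar curvature $k_g$ and a $1$-form
$y$, set
\begin{equation}\label{wsc}
k(g,y)=k_g+2\dv_gy-|y|^2 .
\end{equation}
For exact $y$ this is Perelman's weighted scalar curvature \cite{P}. We use
the same notation along leaves.

\begin{thm}\label{transfer}
Let $(M,F)$ be a foliated manifold with a metric $g^F\oplus g^{F^\perp}$. Let
$y_0\in\Gamma(F^*)$, let $K\subseteq M$ be compact, and let $0<\eta<1$. Near
$K$ there are a smooth metric $G=g\oplus g^\perp$ on $F\oplus F^\perp$, a
$1$-form $Y$, and a Euclidean connection on $\nu=TM/F$ with curvature $R^\nu$,
such that on $K$
\[
g\geq(1-\eta)g^F,\qquad g^\perp\geq\eta^{-1}g^{F^\perp},\qquad
k(G,Y)\geq k(g^F,y_0)-\eta+\eta^{-1}|R^\nu|_G .
\]
\end{thm}

We now describe the method. Let $u$ be either a map to the sphere or a metric
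on $\nu$, that is, a section of the Connes fibration \cite{Co}. Formally, one
runs the leafwise harmonic map flow for $u$ while stretching the leaves by
$\partial_sg=\dd u\otimes\dd u$. The quantity $k(g,y)-\alpha|\dd u|^2$ then
grows at a rate at least proportional to $|\dd u|^4$. This holds for
$\alpha>q-1$ in the case of the sphere, and for all $\alpha>0$ in the case of
the nonpositively curved Connes fibre. The growth can be spent on making
$\alpha$ large. We do not know that this flow exists for all time, and we do
not use it. The main work is to replace it by finitely many scalar equations
of mean curvature type, with errors that do not depend on the geometry created
along the way.

Several ingredients are borrowed. The quantity $k_g-\alpha|\dd u|^2$ occurs in
the coupled Ricci flows of List \cite{Li} and M\"uller \cite{Mu}. We treat
metrics on a flat bundle as Corlette does \cite{Cor}. Lemma \ref{graph} is a
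variant of the Schoen--Yau identity for graphs \cite{SY81}, of which a weighted
form appears in \cite[\S4]{WZ}. To our knowledge, repeated graph deformations
are also used in \cite{OA}. The one deep external input in case (i) is
Gromov's band inequality, Theorem \ref{band} below. Theorems \ref{psc} and
\ref{transfer} need only standard elliptic theory.

Section \ref{s2} constructs the deformation. Section \ref{s3} contains the
proofs of Theorems \ref{psc} and \ref{transfer}. Sections \ref{s4} and
\ref{s5} treat the two cases of Theorem \ref{main}.

\section{Deformation of the leafwise metric}\label{s2}

All differential operators in this section act along the leaves. Subsections
\ref{s2.1}--\ref{s2.4} prepare the key estimate, which is proved in Subsection
\ref{s2.5} and iterated in Subsection \ref{s2.6}.

\subsection{The geometric setup}\label{s2.1}
Fix $\varrho\in C_c^\infty(M,[0,1])$, and put $U=\{\varrho>0\}$ and
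$\bar g=\varrho^{-2}g^F$. On rescaling plaques near $p$ by $1/\varrho(p)$, one
sees that the leaves of $F|_U$ are complete for $\bar g$ and have uniformly
bounded geometry.

A leafwise tensor on $U$ is \emph{tame} if it is smooth on each leaf, and it
and all its leafwise $\bar g$-covariant derivatives are bounded and continuous
on $U$. Restrictions of smooth covariant tensors on $M$ are tame, and so is
$\dd\log\varrho$. Mollifying in foliation charts approximates a tame tensor by
smooth ones, together with its leafwise derivatives, uniformly on compact sets.

A tame tensor \emph{decays} if it tends to $0$ as $\varrho\to0$. By
interpolation, its derivatives then decay as well.

\subsection{Weighted scalar curvature}\label{s2.2}
We encode the weight $y$ by the operator $\delta X=\dv_gX-y(X)$ on vector
fields, and write $k(g,\delta)$ for \eqref{wsc}. Thus if $g$ changes and
$\delta$ is kept, $y$ changes. We call $(g,\delta)$ tame if $g,y$ are tame and
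$g\geq\bar g$. Put $\Ric_\delta=\Ric_g+\nabla y$, and
$(\delta h)^i=(\nabla_j-y_j)h^{ij}$ for a symmetric tensor $h$.

For a vector field $W$ and a function $0\leq\chi\leq1$, \eqref{wsc} gives
\begin{gather}
k(g,\delta-g(W,\cdot))=k(g,\delta)+2\delta W-|W|^2,\label{weight}\\
k(g,\chi\delta_1+(1-\chi)\delta_2)\geq\chi k(g,\delta_1)+(1-\chi)k(g,\delta_2)
-2|\dd\chi|\,|\delta_1-\delta_2|.\label{patch}
\end{gather}

Let $D=\dd+A$ be a Euclidean connection on the trivial bundle $\mathbb R^N$,
with curvature $R^D$. Let $J=(J^a)_{a\leq N}$ be an $\mathbb R^N$-valued
$1$-form, identified by $g$ with $N$ vector fields. Lower indices refer to an
orthonormal frame. Put $A\cdot J=\sum A_iJ_i$ and
$\delta^DJ=\delta J+A\cdot J$. Let $W_J$ be the vector field with components
$\la J_j,\delta^DJ\ra-\sum_i\la J_i,D_iJ_j\ra$. Commuting derivatives in
$\delta W_J$ gives the Bochner formula
\begin{equation}\label{bochner}
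-\sum_a\Ric_\delta(J^a,J^a)=\delta W_J+\sum_{i,j}\la D_iJ_j,D_jJ_i\ra
-|\delta^DJ|^2+\sum_{i,j}\la R^D_{ij}J_i,J_j\ra .
\end{equation}
For a single vector field and $A=0$, it reads
\begin{equation}\label{bochner1}
\delta(\nabla_JJ)=\tr\big((\nabla J)^2\big)+\Ric_\delta(J,J)+J(\delta J).
\end{equation}

\begin{lemma}\label{change}
Let $g'$ be a metric with $g'^{-1}=g^{-1}-h$. Let $\Gamma=\nabla'-\nabla$ and
$\mQ=g'^{kl}\Gamma^i_{jk}\Gamma^j_{il}$. Then
\[
k(g',\delta)=k(g,\delta)+\delta(\delta h)-\la\Ric_\delta,h\ra+\mQ .
\]
\end{lemma}

\begin{proof}
Put $a=g'^{-1}$. The weight of $(g',\delta)$ is $y'_k=y_k+\Gamma^i_{ik}$, and
$k(g',\delta)=\la\Ric'_\delta,a\ra+\delta(ay')$. The formula for the difference
of two Ricci tensors gives
\[
(\Ric'_\delta)_{jk}=(\Ric_\delta)_{jk}+(\nabla_i-y_i)\Gamma^i_{jk}
-\Gamma^i_{jl}\Gamma^l_{ik}.
\]
From $\nabla_ia^{jk}=-\Gamma^j_{il}a^{lk}-\Gamma^k_{il}a^{jl}$ we get
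\[
a^{jk}(\nabla_i-y_i)\Gamma^i_{jk}=\delta(a^{jk}\Gamma_{jk})+2\mQ,\qquad
a^{jk}\Gamma_{jk}+ay'=-\delta a .
\]
Hence $k(g',\delta)=\la\Ric_\delta,a\ra-\delta(\delta a)+\mQ$. Now subtract the
same identity for $g'=g$.
\end{proof}

\subsection{Stretching in one direction}\label{s2.3}
Given $\tau>0$ and a $1$-form $\theta$, put
\begin{equation}\label{rankone}
g'=g+\tau\,\theta\otimes\theta,\qquad c=(1+\tau|\theta|^2)^{-1/2},\qquad
J=c\,g^{-1}\theta .
\end{equation}
Then $g'^{-1}=g^{-1}-\tau J\otimes J$ and
$\tau|J|_g^2=\tau|\theta|^2_{g'}=1-c^2$.

\begin{lemma}\label{graph}
Suppose that $\delta J=c^2b+z$ for functions $b,z$, and let
$\delta'=\delta+\tau bc\,\theta$. Then
\[
k(g',\delta')\geq k(g,\delta)+\tau\big(c^2|\nabla\theta|_{g'}^2+z^2+2J(z)
-b^2-|\dd\theta|_g^2\big).
\]
\end{lemma}

\begin{proof}
Multiplying $\theta,b,z$ by $\sqrt\tau$, we may assume $\tau=1$. By
\eqref{weight},
\[
k(g,\delta')=k(g,\delta)-2\delta(bJ)-b^2(1-c^2),
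\]
and $\delta'J=b+z$. By Lemma \ref{change} and \eqref{bochner1},
\[
k(g',\delta')=k(g,\delta')+(b+z)^2+2J(b+z)+\tr\big((\nabla J)^2\big)+\mQ .
\]
Together these give
\[
k(g',\delta')=k(g,\delta)+z^2+2J(z)-c^2b^2+\tr\big((\nabla J)^2\big)+\mQ .
\]
Write $\nabla_i\theta_j=S_{ij}+T_{ij}$ with $S$ symmetric and $T$ skew. From
now on take norms and contractions with $g'$. Since
$\nabla_iJ^j=c\,g'^{jl}\nabla_i\theta_l$, we have
$\tr((\nabla J)^2)=c^2(|S|^2-|T|^2)$. Also
$g'_{il}\Gamma^l_{jk}=\theta_iS_{jk}+\theta_kT_{ji}+\theta_jT_{ki}$, so that
\[
\mQ=|S\theta-T\theta|^2-2|T\theta|^2-(1-c^2)|T|^2\geq-2(1-c^2)|T|^2 .
\]
Thus $\tr((\nabla J)^2)+\mQ\geq c^2|\nabla\theta|^2-2|T|^2$, and
$2|T|^2\leq|\dd\theta|^2_g$.
\end{proof}

\begin{lemma}\label{solve}
Let $(g,\delta)$, a $1$-form $\omega$ and a function $b$ be tame. Let
$\tau,\Lambda,\rho>0$ and $H(t)=\Lambda\rho\tan(t/\rho)$. There is a tame
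function $v$ with $\sup|v|<\pi\rho/2$ such that, for $\theta=\omega+\dd v$,
\begin{equation}\label{pde}
\delta J=c^2b+H(v)/\tau .
\end{equation}
If $\omega$ and $b$ decay, so does $v$.
\end{lemma}

\begin{proof}
By rescaling, assume $\tau=1$. On each leaf we apply the continuity method to
the data $(s\omega,sb)$, $0\leq s\leq1$, starting from $v=0$. We work with
functions of finite uniform $C^{2,1/2}$-norm and $\sup|v|<\pi\rho/2$. By
Schauder theory such solutions have bounded derivatives of all orders. The
linearization is uniformly elliptic, with zeroth order coefficient
$-H'\leq-\Lambda$, and hence is invertible. So it suffices to find a priori
bounds. We use the Omori--Yau maximum principle, and $C$ denotes constants
depending only on bounds for the data.

We have $\delta J=c\,g'^{ij}(\nabla_i\omega_j+\nabla_i\nabla_jv)-y(J)$. Along
Omori--Yau sequences for $\pm v$, this gives $\sup|H(v)|\leq C$.

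Next let $w=1/c$. Then
$\nabla_JJ=c\,g'^{-1}\dd w+c\,g^{-1}(\iota_J\dd\omega)$ and
$|\nabla J|_g\leq|\nabla\theta|_{g'}$. Along an Omori--Yau sequence for $w$ we
have $\dd w\to0$ and $\limsup\nabla^2w\leq0$, so
\[
\delta(\nabla_JJ)\leq C+Cc|\nabla\theta|_{g'}+o(1),\qquad
J(\delta J)\geq H'(v)J(v)-C+o(1).
\]
Since $\tr((\nabla J)^2)\geq c^2|\nabla\theta|^2_{g'}-C$, formula
\eqref{bochner1} yields $H'(v)J(v)\leq C+o(1)$. But $J(v)\geq w-1-|\omega|$.
Therefore $\sup w\leq C$. The interior $C^{1,\gamma}$ and Schauder estimates
\cite[Chapters 13 and 6]{GT} now bound all derivatives, uniformly over the
leaves. This proves existence on each leaf.

The maximum principle, applied to a difference, shows that the solution is
unique in this class, on each leaf and on its universal covering. This implies
continuity on $U$, as follows. Let $p_j\to p$, and let $\widetilde L$ be the
universal covering of the leaf through $p$. Since $\widetilde L$ has no
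holonomy, its compact subsets lift to nearby leaves. We obtain local
diffeomorphisms $\phi_j$ from an exhaustion of $\widetilde L$ to the leaves
through $p_j$, sending a base point to $p_j$, under which the data converge in
$C^\infty_{\rm loc}$. Any subsequential limit of $\phi_j^*v$ solves
\eqref{pde} on $\widetilde L$ with the same bounds, so it is the lift of $v$.
Thus $v$ is tame.

Finally, \eqref{pde} can be written as
$\mathcal Lv-\lambda v=O(|\omega|+|\nabla\omega|+|b|)$. Here
$\lambda=H(v)/v\geq\Lambda$, and $\mathcal L$ is elliptic, has bounded
coefficients and kills constants. For small $s>0$ we have
$\mathcal L\varrho^s\leq\frac\Lambda2\varrho^s$. If the data decay, the maximum
principle gives $|v|\leq\ve+C_\ve\varrho^s$ for each $\ve>0$.
\end{proof}

\subsection{Transverse metrics and maps to the sphere}\label{s2.4}
We treat two kinds of \emph{fields} $u$ at the same time. Each field
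determines an $\mathbb R^N$-valued $1$-form $\omega$ and a Euclidean connection
$D=\dd+A$ on $\mathbb R^N$. Each tame $v:U\to\mathbb R^N$ with $|v|\leq1$
determines a new field $u_v$, whose form we denote by $\omega_v$.

\smallskip
\noindent\emph{Case I.} Put $m=1$ and $\alpha_0=0$. Fix a smooth metric $u_0$
on $\nu=TM/F$. Let $V$ be the bundle of symmetric endomorphisms of $(\nu,u_0)$,
and fix a smooth isometric embedding $V\subseteq M\times\mathbb R^N$. Write the
leafwise flat Bott connection as $\nabla^\nu=D^0+\omega^0$, where $D^0$ is
Euclidean and $\omega^0$ is $V$-valued.

A field is a metric $u=u_0(B\cdot,B\cdot)$, where $B$ is positive symmetric and
$B^{\pm1}$ are tame. Write
\[
B\nabla^\nu B^{-1}=D^0+\Xi+\omega,
\]
with $\Xi$ skew and $\omega$ symmetric. Then
$|\omega|=\frac12|\nabla^\nu u|_u$. Let $D$ be induced by $D^0+\Xi$ on $V$, and
by $\dd$ on $V^\perp$. If $\xi$ is the $V$-component of $v$, put
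$u_v=u_0(e^{-\xi}B\cdot,e^{-\xi}B\cdot)$.

\smallskip
\noindent\emph{Case II.} Put $m=0$, $\alpha_0=q-1$ and $N=n+1$. A field is a
tame map $u:U\to S^n(1)\subseteq\mathbb R^N$. Put $\omega=\dd u$ and
$Av=\la\omega,v\ra u-\la u,v\ra\omega$. If $\xi$ is the component of $v$
orthogonal to $u$, put $u_v=(u+\xi)/|u+\xi|$. Note that $\dist(u_v,u)\leq|v|$.

\begin{lemma}\label{fields}
There is a constant $C$, depending only on $n$ in Case II, such that the
following hold for every field $u$ and every metric $g\geq\bar g$.
\begin{itemize}
\item[(a)] $\dd^D\omega=0$ and $|A|^2+|R^D|\leq C(m+|\omega|^2)$.
\item[(b)] If $\theta$ is an $\mathbb R^N$-valued $1$-form and
$\Theta=\sum_a\theta^a\otimes\theta^a$, then
\[
\sum_{i,j}\la R^D_{ij}\theta_i,\theta_j\ra\geq-\alpha_0|\Theta|^2
-C|\theta|^3|\theta-\omega|-C(m+|\omega|^2+|\theta|^2)|\theta-\omega|^2 .
\]
\item[(c)] $|\omega_v|^2\leq|\omega+Dv|^2+C|v|^2(|\omega+Dv|^2+|\omega|^2)$.
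\end{itemize}
\end{lemma}

\begin{proof}
In Case I, flatness gives $\dd^D\omega=0$ and
$R^D_{ij}=-\ad[\omega_i,\omega_j]$ on $V$. The skew part of
$(\Xi+\omega)B=-D^0B+B\omega^0$ is $\Xi B+B\Xi=[B,\omega+\omega^0]$. In an
eigenbasis of $B$ this shows that $|\Xi|\leq|\omega|+|\omega^0|$, whatever the
size of $B$. This proves (a).

Let $\theta'$ be the $V$-component of $\theta$. Its contribution to the sum in
(b) is
\[
\sum\la[\omega_i,\omega_j],[\theta'_i,\theta'_j]\ra\geq
-\tfrac14\sum\big|[\omega_i,\omega_j]-[\theta'_i,\theta'_j]\big|^2 .
\]
The contribution of $V^\perp$ is at least $-C|\theta-\omega|^2$. This proves
(b).

Up to orthogonal conjugation, $\omega_v$ is the symmetric part of
$e^{-\xi}(D^0+\Xi+\omega)e^{\xi}$, which is
$\frac{\sinh(\ad\xi)}{\ad\xi}D\xi+\cosh(\ad\xi)\omega$. As $\omega+D\xi$ is the
$V$-component of $\omega+Dv$, (c) follows.

In Case II we have
$R^D_{ij}v=\la\omega_j,v\ra\omega_i-\la\omega_i,v\ra\omega_j$, and (a) is
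clear. The sum in (b) is $\tr(P^2)-(\tr P)^2$, where
$P_{ij}=\la\omega_i,\theta_j\ra$. So (b) follows from
$|P-\Theta|\leq|\theta||\theta-\omega|$ and $(\tr\Theta)^2\leq q|\Theta|^2$.
For (c), use $\dd(u+\xi)=\omega+D\xi-\la\omega,\xi\ra u$ and $|u+\xi|\geq1$.
\end{proof}

\subsection{The key estimate}\label{s2.5}
A constant is \emph{structural} if it depends only on $q$, $N$ and the constant
of Lemma \ref{fields}. In the rest of this section $C,C_1,C_2$ are structural.

A \emph{state} is a tame triple $(g,\delta,u)$. We write $k=k(g,\delta)$ and
$e=|\omega|_g^2$. A \emph{step of size $\tau$} replaces it by a state
$(g',\delta',u_v)$ such that $g'\geq g$, $\tau e'\leq2N$, and $v$ decays if
$\omega$ does.

\begin{prop}\label{step}
There is a structural constant $\Lambda_0$ such that the following holds for
$\Lambda\geq\Lambda_0$ and every state with $\tau(m+e)\leq4N$.

\emph{(i)} In Case II there is a step of size $\tau$ with
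\[
k'-\Lambda e'\geq k-\Lambda e+\Lambda^2|v|^2/(4\tau).
\]

\emph{(ii)} In either case, let $\alpha_0<\alpha\leq\Lambda$. There are
$\mu,\ve_0,C_*>0$, depending only on $\alpha$, $\Lambda$ and structural
constants, with the following property. Let $0<\ve\leq\ve_0$, and let
$\Psi\in C^\infty([0,\infty))$ satisfy
\begin{equation}\label{Psi}
\Psi(0)=0,\quad\alpha\leq\Psi'\leq\Lambda,\quad t|\Psi''(t)|\leq\ve,\quad
\Psi'=\Lambda\ \text{on }[L,\infty).
\end{equation}
If $\tau$ is small enough in terms of $\ve$, $L$ and structural constants, then
there is a step of size $\tau$ with
\begin{equation}\label{gain}
k'-\Psi(e')\geq k-\Psi(e)+\mu\tau e'^2+\mu|v|^2/\tau-C_*\ve\tau m .
\end{equation}
\end{prop}

None of these constants involves the curvature of $g$ or the weight $y$. This
is what allows us to iterate.

\begin{proof}
\emph{Step 1: the construction.}
Put $b=-A\cdot\omega$ and $(g_0,\delta_0)=(g,\delta)$. For $a=1,\dots,N$ in
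turn, apply Lemma \ref{solve} to $(g_{a-1},\delta_{a-1})$, $\omega^a$ and
$b^a$. This gives $v^a$ and $\theta^a=\omega^a+\dd v^a$. Define
$g_a,c_a,J^a,\delta_a$ by \eqref{rankone} and Lemma \ref{graph}, and put
$z^a=H(v^a)/\tau$. Then
\begin{equation}\label{system}
\delta_{a-1}J^a=c_a^2b^a+z^a,\qquad\Lambda|v|\leq\tau|z|,\qquad
h:=g^{-1}-g_N^{-1}=\tau\sum_aJ^a\otimes J^a .
\end{equation}
We write $|\cdot|_a$ and $\nabla^a$ for the norm and the connection of $g_a$.

Take $\rho$ so small that $|v|\leq1$. We have $\omega+Dv=\theta+Av$ and
$\tau|A|^2\leq C$. So by Lemma \ref{fields}(c) there is $C_1\geq1$ such that,
for any metric $g'\geq g$ with $\tau|\theta|_{g'}^2\leq N$,
\begin{equation}\label{ehat}
e'=|\omega_v|^2_{g'}\leq\hat e:=|\theta|^2_{g'}+2\la\theta,Av\ra_{g'}
+C_1|v|^2/\tau .
\end{equation}
In particular $\tau e'\leq N+C|v|$. We fix a structural $\rho$ for which this
is at most $2N$. Define
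\[
x_0=\sum_a|\theta^a|_a^2,\qquad x=x_0+C_1|v|^2/\tau,\qquad
\bar x=x+2|\la\theta,Av\ra_N| .
\]
Since $\tau|\theta|_N^2\leq\tau x_0\leq N$, we may use \eqref{ehat} with
$g'=g_N$. In that case $e'\leq\bar x\leq Cx$.

\smallskip
\emph{Step 2: a rough estimate, valid everywhere.}
We have $H'=\Lambda+H^2/(\Lambda\rho^2)$ and
$J^a(v^a)\geq-\omega^a(J^a)\geq-2\sqrt N/\tau$. For large $\Lambda$ it follows
that
\[
2\tau J^a(z^a)=2H'(v^a)J^a(v^a)\geq2\Lambda J^a(v^a)-\tfrac12\tau(z^a)^2 .
\]
Moreover,
\begin{align*}
2J^a(v^a)+|\omega^a|^2_{a-1}-|\theta^a|_a^2
&=|\omega^a-c_a\theta^a|_{a-1}^2+2c_a(1-c_a)|\theta^a|^2_{a-1}\\
&\geq|\omega^a-c_a\theta^a|_{a-1}^2+\tau|\theta^a|_a^4 .
\end{align*}
Introduce the nonnegative functions
\[
\mH=\sum_ac_a^2|\nabla^{a-1}\theta^a|_a^2,\qquad
\mD=\sum_a\big(|\omega^a|_0^2-|\omega^a|_{a-1}^2
+|\omega^a-c_a\theta^a|^2_{a-1}\big).
\]
As $\dd\theta=-A\wedge\omega$, we have $|b|^2+|\dd\theta|^2\leq C(m+e^2)$.
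Summing Lemma \ref{graph} over $a$ gives
\[
k(g_N,\delta_N)-k+\Lambda(e-x_0)\geq\tau\mH+\tfrac12\tau|z|^2+\Lambda\mD
+\tfrac\Lambda N\tau x_0^2-C\tau(m+e^2).
\]
From $e\leq2\mD+2x_0$ and $\tau e\leq4N$ we get
$\tau e^2\leq16N\mD+4\tau x_0^2$. From $\Lambda|v|\leq\tau|z|$ and $|v|\leq1$
we get
\begin{gather*}
\Lambda(\bar x-x_0)\leq\big(\tfrac{C_1}\Lambda+\tfrac18\big)\tau|z|^2
+C\tau(x_0^2+m+e^2),\\
x^2\leq2x_0^2+2C_1^2\Lambda^{-2}|z|^2 .
\end{gather*}
Therefore, if $\Lambda_0$ is large enough,
\begin{equation}\label{rough}
k(g_N,\delta_N)-k+\Lambda(e-\bar x)\geq\tau\mH+\tfrac14\tau|z|^2+\mD+\tau x^2
-C_2\tau m .
\end{equation}
Taking $(g',\delta')=(g_N,\delta_N)$ proves (i).

\smallskip
\emph{Step 3: the metric in} (ii).
Enlarge $L$ so that $L\geq1$ and $L^2\geq2C_2$. Put
\[
\beta=\Psi'(x)/\Lambda\in[\alpha/\Lambda,1],\qquad g'^{-1}=g^{-1}-\beta h .
\]
Then $g\leq g'\leq g_N$. It remains to choose $\delta'$. For a candidate
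$\tilde\delta$, write
\[
\mG(\tilde\delta)=k(g',\tilde\delta)-\Psi(e')-k+\Psi(e).
\]
On the open set $\{x>L\}$ we have $g'=g_N$ and
$\Psi(e)-\Psi(\bar x)\geq\Lambda(e-\bar x)$. So \eqref{rough} gives
\begin{equation}\label{high}
\mG(\delta_N)\geq\tau\mH+\tfrac14\tau|z|^2+\mD+\tfrac12\tau x^2
\qquad\text{on }\{x>L\}.
\end{equation}

Choose $L'=L'(L,\ve)$ and a cut-off function $\chi$ of $x$ such that $\chi=1$
for $x\leq2L$, $\chi=0$ for $x\geq L'/2$, and $x|\chi'(x)|\leq\ve$. We require
$\tau\leq\ve^2/L'$. On $\Omega=\{x<L'\}$ we then have
\[
\tau(m+x)\leq2\ve^2 .
\]

\smallskip
\emph{Step 4: sizes of the terms on $\Omega$.}
From now on $O(\cdot)$ allows constants depending on $\alpha$, $\Lambda$ and
structural constants, and $\ve_0$ is small in terms of these. Unmarked norms
refer to $g$. Put
\[
\mE=|D\theta|^2+|z|^2+|\dd v|^2/\tau+x^2+m .
\]
Since $c_a^2\geq1-\tau x$, all $g_a$ and $g'$ equal $g$ up to a relative error
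$O(\tau x)$. In particular $|\theta|^2\leq2x$, so \eqref{ehat} applies on
$\Omega$ and gives $e'\leq Cx$.

The tensors $\sqrt\tau J$, $g_a$ and $\tau x_0$ are universal smooth functions
of $\sqrt\tau\theta$, and $|v|^2\leq\tau x$. Expanding these functions and $H$,
we find
\begin{equation}\label{size1}
\begin{gathered}
J=\theta+O(\tau x^{3/2}),\qquad\nabla J=\nabla\theta+O(\tau x|\nabla\theta|),\\
x_0=|\theta|^2+O(\tau x^2),\qquad\Lambda v=\tau z+O(\tau^2x|z|).
\end{gathered}
\end{equation}
Next, $e\leq4x+2|\dd v|^2$ and $\tau|\dd v|^2\leq C$. Hence
$(m+e)^2\leq C\mE$. With Lemma \ref{fields}(a) and \eqref{system}, this gives
\begin{equation}\label{size2}
\begin{gathered}
|A|^2+|R^D|+|b|+|\nabla\theta|=O(\sqrt\mE),\qquad
|\dd v|+|Av|=O(\sqrt{\tau\mE}),\\
|\dd x|=O(\sqrt{x\mE}),\qquad
\sqrt x\,(|\dd\beta|+|\dd\chi|)=O(\ve\sqrt\mE),\\
|\delta_a-\delta|+|\nabla^a-\nabla|+|\nabla'-\nabla|=O(\tau\sqrt{x\mE}).
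\end{gathered}
\end{equation}
By \eqref{system}, the choice of $b$, and $\dd^D\omega=0$, it follows that
\begin{equation}\label{size3}
\begin{gathered}
\delta^DJ=z+A\cdot\dd v+O(\ve\sqrt\mE),\qquad DJ=D\theta+O(\ve\sqrt\mE),\\
\dd^D\theta=A\wedge\dd v,\qquad
(m+e+x)|\dd v|^2\leq2|\dd v|^4+O(\ve\mE).
\end{gathered}
\end{equation}

We write $P\succeq P'$ if $P\geq P'+\delta W+O(\ve\tau\mE)$ on $\Omega$, for a
tame vector field $W$ that is $O(\tau\sqrt{x\mE})$ on $\Omega$. By
\eqref{size2}, this relation may be multiplied by $\beta$.

\smallskip
\emph{Step 5: a sharp estimate on $\Omega$.}
Apply Lemma \ref{change} to $\beta h$. We have
$\mQ=O(\tau^2x\mE)=O(\ve\tau\mE)$. Since
$\delta h=\tau\sum((\delta J^a)J^a+\nabla_{J^a}J^a)$, the vector field
$\delta(\beta h)$ is $O(\tau\sqrt{x\mE})$, and so is $\tau W_J$. We express
$\la\Ric_\delta,h\ra$ by \eqref{bochner}, and only then replace $J$ by $\theta$
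in the two sums. Lemma \ref{fields}(b), \eqref{size3} and
$|\theta|^3|\dd v|=O(\ve\mE)$ give
\begin{equation}\label{lowk}
k(g',\delta)-k\succeq\tau\beta\big(|D\theta|^2-|\delta^DJ|^2
-\alpha_0|\Theta|^2\big)-C\tau|\dd v|^4 .
\end{equation}

We turn to $\Psi$. Let $\mR(t)=\Psi(t)-\Psi(x)-\Psi'(x)(t-x)$. By \eqref{Psi},
\[
|\mR(t)|\leq\ve\big(t\log(t/x)-t+x\big)\leq\ve(t-x)^2/x\qquad(x>0).
\]
Since $\hat e-x=O(\sqrt{\tau x\mE})$, we get $\mR(\hat e)=O(\ve\tau\mE)$. This
also holds where $x=0$, because there $\hat e=0$. Hence
\begin{equation}\label{lowPsi}
\Psi(e)-\Psi(e')\geq\Lambda\beta(e-\hat e)+\mR(e)+O(\ve\tau\mE).
\end{equation}
Using $e=|\theta-\dd v|^2$, \eqref{ehat} and \eqref{size1}, we compute
\[
e-\hat e=|\dd v|^2-2\la J,Dv\ra+\tau\beta|\Theta|^2-C_1|v|^2/\tau
+O(\ve\tau\mE).
\]
The identity $\delta(\sum v^aJ^a)=\la J,Dv\ra+\la\delta^DJ,v\ra$ shows that
$-2\Lambda\la J,Dv\ra\succeq2\tau\la\delta^DJ,z\ra$. By \eqref{size3},
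\[
2\la\delta^DJ,z\ra-|\delta^DJ|^2=|z|^2-|\delta^DJ-z|^2
\geq|z|^2-C|\dd v|^4+O(\ve\mE).
\]
Also $\Lambda C_1|v|^2/\tau\leq\frac12\tau|z|^2$. Adding \eqref{lowk} and
\eqref{lowPsi}, we obtain
\begin{equation}\label{low1}
\begin{split}
\mG(\delta)\succeq{}&\tau\beta\big(|D\theta|^2+\tfrac12|z|^2
+(\Lambda\beta-\alpha_0)|\Theta|^2\big)\\
&+\big[\Lambda\beta|\dd v|^2+\mR(e)-C\tau|\dd v|^4\big].
\end{split}
\end{equation}

We claim that the square bracket is at least
$\frac\alpha4|\dd v|^2+O(\ve\tau\mE)$. Fix $\ell$ large in terms of $\alpha$
and $\Lambda$. If $e\leq\ell x$, then $|\dd v|^2=O(x)$ and
$e-x=O(\sqrt{\tau x\mE})$. So $\mR(e)$ and $\tau|\dd v|^4$ are both
$O(\ve\tau\mE)$, and the claim holds. If $e>\ell x$, then
$\big||\dd v|^2-e\big|\leq C\ell^{-1/2}e$. As $\Psi(e)\geq\alpha e$,
\[
\Lambda\beta|\dd v|^2+\mR(e)\geq\Psi(e)-C\Lambda\ell^{-1/2}e
\geq\tfrac34\Psi(e).
\]
It remains to check that $C\tau e^2\leq\frac14\Psi(e)$. For $e\leq2L$ this
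follows from $\tau e\leq2\ve^2$. For $e\geq2L$ it follows from $\tau e\leq4N$
and $\Psi(e)\geq\Lambda e/2$, provided $\Lambda_0$ is large; here it matters
that $C$ is structural. The claim is proved.

Now $\Lambda\beta-\alpha_0\geq\alpha-\alpha_0>0$,
$|\Theta|^2\geq|\theta|^4/q$ and $x^2\leq C(|\theta|^4+|z|^2)$. Thus
\eqref{low1} gives $\mG(\delta)\succeq\mu_1\tau(\mE-m)$, for some $\mu_1>0$
depending only on $\alpha$, $\Lambda$ and structural constants. Let $W$ be the
vector field in this relation, and put $\delta_*=\delta+\frac12g'(W,\cdot)$. By
\eqref{weight}, this change cancels $\delta W$ at the cost
$\frac14|W|_{g'}^2=O(\ve\tau\mE)$. Therefore
\begin{equation}\label{low2}
\mG(\delta_*)\geq\mu_1\tau(\mE-m)+O(\ve\tau\mE)\qquad\text{on }\Omega .
\end{equation}

\smallskip
\emph{Step 6: gluing the weights.}
On $\Omega\cap\{x>L\}$, Step 4 gives
\begin{gather*}
\mH=|\nabla\theta|^2+O(\ve\mE),\qquad\mD\geq\tfrac12|\dd v|^2+O(\ve\tau\mE),\\
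|D\theta|^2\leq2|\nabla\theta|^2+C(x^2+|\dd v|^2/\tau).
\end{gather*}
By \eqref{high}, after decreasing $\mu_1$, the bound \eqref{low2} holds there
for $\mG(\delta_N)$ too. Put $\delta'=\chi\delta_*+(1-\chi)\delta_N$. Since
$|\dd\chi||\delta_*-\delta_N|=O(\ve\tau\mE)$, \eqref{patch} shows that
\eqref{low2} holds for $\mG(\delta')$ on all of $\Omega$. Outside $\Omega$ we
have \eqref{high}. For small $\ve_0$ we can absorb $O(\ve\tau(\mE-m))$, and
conclude that on $U$
\[
\mG(\delta')\geq\mu_2\tau(x^2+|z|^2)-C_*\ve\tau m,\qquad
\mu_2=\min\{\mu_1/2,1/4\}.
\]
As $e'\leq Cx$ and $\tau|z|\geq\Lambda|v|$, this proves \eqref{gain}.
\end{proof}

\subsection{Iteration}\label{s2.6}
Let $\Psi_0$ satisfy \eqref{Psi}. Then so does
$\Psi_s(t)=(1-s)\Psi_0(t)+s\Lambda t$, for $0\leq s\leq1$. Given a state and
$\kappa>0$, choose $\tau\leq1$ small enough for Proposition \ref{step}(ii),
with $j_0=1/(\kappa\tau)$ an integer.

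Perform $j_0$ steps, using $\Psi_{(j-1)\kappa\tau}$ in the $j$-th. This is
possible because each step restores $\tau(m+e)\leq4N$. Let $v_j,k_j,e_j$ be
the data produced by the $j$-th step. Summing \eqref{gain} and applying the
Cauchy--Schwarz inequality, we get
\begin{equation}\label{iterate}
\begin{split}
k_{j_0}-\Lambda e_{j_0}\geq{}&k-\Psi_0(e)+\mu\kappa\Big(\sum_j|v_j|\Big)^2
-\frac{C_*\ve m}\kappa\\
&+\tau\sum_j\Big(\mu e_j^2-\kappa\big(\Lambda e_j-\Psi_0(e_j)\big)\Big).
\end{split}
\end{equation}

\section{Proofs of Theorems \ref{psc} and \ref{transfer}}\label{s3}

This section uses Case I of the deformation.

\begin{proof}[Proof of Theorem \ref{transfer}]
We may assume $F\neq TM$. Take $\varrho=1$ near $K$. Start from the state with
metric $\bar g$, weight $y_0$ and field $u_0$. Fix
$\Lambda\geq\max\{\Lambda_0,1+2/\eta\}$, and $0<\alpha\leq1$ with
$\alpha\sup e\leq\eta/4$.

Since $\int^\infty\dd t/t$ diverges, for each $\ve>0$ there are $L$ and
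$\Psi_0$ satisfying \eqref{Psi} with $\Psi_0'=\alpha$ on $[0,\sup e]$. Take
$\kappa=\sqrt\ve$. Each term of the last sum in \eqref{iterate} is at least
$-\kappa^2\Lambda^2/(4\mu)$. So on $K$,
\[
k_{j_0}-\Lambda e_{j_0}\geq k(g^F,y_0)-\frac\eta4
-\sqrt\ve\Big(C_*+\frac{\Lambda^2}{4\mu}\Big).
\]
Choose $\ve$ small, and approximate the final state by a smooth one. We obtain
smooth $g,y,u$ near $K$ such that, on $K$, $g\geq(1-\eta)g^F$ and
\begin{equation}\label{flat}
k(g,y)-\Lambda|\omega|_g^2\geq k(g^F,y_0)-\eta/2 .
\end{equation}

Identify $F^\perp$ with $\nu$ and put $G_t=g\oplus t^2u$. Let $Y$ equal
$y+\frac12\tr(u^{-1}\nabla^\nu u)$ on $F$, and $0$ on $F^\perp$. In a foliation
chart centred at $p\in K$, multiply the transverse coordinates by $t$. As
$t\to\infty$, $G_t$ converges smoothly to a block metric $g\oplus u$ on the
product of a plaque with $\mathbb R^{n-q}$, whose coefficients depend only on
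the plaque variable. The form $Y$ converges to $y+\dd\log\sqrt{\det u}$. The
convergence is uniform in $p$.

Compare this limit with the product of $(g,y)$ and Euclidean space. Both have
the same operator $\delta$. In Lemma \ref{change} we then have $\delta h=0$,
$\la\Ric_\delta,h\ra=0$ and $\mQ=-\frac14|\dd u|_u^2=-|\omega|^2$. Hence
\[
k(G_t,Y)\longrightarrow k(g,y)-|\omega|_g^2\qquad\text{uniformly on }K .
\]

Extend the leafwise connection $D^0+\Xi$ to a Euclidean connection on
$(\nu,u_0)$. Its curvature along $F$ is $-[\omega_i,\omega_j]$, so
$|R^\nu|_{G_t}\leq2|\omega|^2_g+O(1/t)$. By \eqref{flat}, $G=G_t$ has the
required properties for large $t$.
\end{proof}

For any $(G,Y)$ and any compactly supported function $\phi$, integration by
parts gives
\begin{equation}\label{spectral}
\int4|\dd\phi|^2+k_G\phi^2=\int|2\dd\phi+\phi Y|^2+k(G,Y)\phi^2
\geq\int k(G,Y)\phi^2 .
\end{equation}

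\begin{proof}[Proof of Theorem \ref{psc}]
If $n=2$, then $F=TM$. Let $n\geq3$. Theorem \ref{transfer}, with $K=M$ and
$y_0=0$, gives $(G,Y)$ with $k(G,Y)>0$. Since $4(n-1)/(n-2)>4$,
\eqref{spectral} shows that the conformal Laplacian
$-\frac{4(n-1)}{n-2}\Delta_G+k_G$ is positive. If $\phi>0$ is its first
eigenfunction, then $\phi^{4/(n-2)}G$ has positive scalar curvature.
\end{proof}

\section{Proof of Theorem \ref{main}: the nonspin case}\label{s4}

In this section and the next we suppose, for a contradiction, that $k^F\geq0$.
Then $k^F\geq Q_f$ on all of $M$. Put $K_0=\supp(\dd f)$. Subsection \ref{s4.1}
applies to both cases of the theorem.

\subsection{Two preparations}\label{s4.1}
First, $f(M\setminus K_0)$ lies in the compact set
$f(K_0\cap\{\dd f=0\})$, which has measure zero by Sard's theorem. So there are
concentric balls $B_s\subseteq S^n(1)$ and $r>0$ such that
\begin{equation}\label{ball}
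f^{-1}(B_{3r})\subseteq K_0 .
\end{equation}
Second, a weight can make the curvature inequality strict on $K_0$.

\begin{lemma}\label{spread}
There is a compactly supported $y_0\in\Gamma(F^*)$ such that
$k(g^F,y_0)\geq Q_f$ on $M$, with strict inequality on $K_0$.
\end{lemma}

\begin{proof}
The function $k(g^F,y)$ is concave in $y$, and $K_0$ is compact. By averaging,
it suffices to achieve strictness at one given point $p\in K_0$ where
$k^F=Q_f$.

Join $p$, by an embedded arc in its leaf, to a point where $k^F>Q_f$. Extend
the velocity to a section of $F$. We get a relatively compact flow box with
coordinates $(t,\zeta)$, $0<t<3$, such that $\partial_t\in F$, $p=(1,0)$, and
$k^F-Q_f$ has a positive lower bound for $t\geq2$. Solving an ordinary
differential equation gives a positive multiple $X$ of $\partial_t$ with zero
leafwise divergence.

Let $a(t)=e^{-1/t}$ for $t\leq2$, with $a=0$ near $3$. Let $\chi(\zeta)\geq0$
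be a bump function with $\chi(0)=1$. If $y_0$ is dual to $s\chi aX$, then
\[
k(g^F,y_0)=k^F+s\chi\big(2a'X(t)-s\chi a^2|X|^2\big).
\]
As $a^2/a'$ is bounded on $(0,2]$, any small $s>0$ works.
\end{proof}

\subsection{Deforming the map}\label{s4.2}
Assume now that we are in case (i). By Lemma \ref{spread} and compactness,
there are $\alpha>q-1$ and $\sigma_0>0$ such that
\begin{equation}\label{start}
k(g^F,y_0)\geq\alpha\big|\dd f|_F\big|^2+2\sigma_0\ \text{ on }K_0,\qquad
k(g^F,y_0)\geq0\ \text{ on }M .
\end{equation}
As in \cite[\S3]{G18}, embed $\mathbb T^{n-1}\times[-2,2]$ in $B_{r/2}$. Let
$w>0$ be the distance in the sphere between $\mathbb T^{n-1}\times\{-1\}$ and
$\mathbb T^{n-1}\times\{1\}$.

We use Case II, whose structural constants depend only on $n$. We can
therefore fix all parameters before choosing $\varrho$. We do so in the
following order.
\begin{enumerate}
\item Take $\Lambda\geq\max\{\Lambda_0,\alpha\}$ with
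$\Lambda rw>2\pi\sqrt{33N}$. Let $\mu$ and $\ve=\ve_0$ be given by Proposition
\ref{step}(ii).
\item Take $t_0>0$, $L$ and $\Psi_0$ satisfying \eqref{Psi}, such that
$\Psi_0'=\Lambda$ on $[0,t_0]$, and $\Psi_0'(t)=\alpha$ whenever
$\sigma_0/\Lambda\leq t\leq\sup|\dd f|_F|^2$. This is possible because
$\int\dd t/t$ diverges at both $0$ and $\infty$. Note that
$\Psi_0(t)\leq\alpha t+\sigma_0$ for $t\leq\sup|\dd f|_F|^2$.
\item Put $\kappa=\mu t_0/\Lambda$, so that
$\kappa(\Lambda t-\Psi_0(t))\leq\mu t^2$ for all $t\geq0$. Take $\tau$ as in
Subsection \ref{s2.6}, with $\tau\sup|\dd f|_F|^2\leq4N$.
\item Take $T=2^{j_1}\tau$, $j_1\geq1$, so large that
$\Lambda^2r^2/(8T)\leq\min\{\sigma_0,\mu\kappa r^2\}$.
\item Using completeness, take $\varrho$ equal to $1$ near
$K_0\cup\supp(y_0)$, with $(q-1)|\dd\varrho|^2\leq\Lambda^2r^2/(72T)$.
\end{enumerate}

Start from the state with metric $\bar g=\varrho^{-2}g^F$, weight
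$y_0-(q-1)\dd\log\varrho$ and field $f$. Then $e=|\dd f|_F|^2$. The conformal
change formula gives $k=\varrho^2k(g^F,y_0)-(q-1)|\dd\varrho|_{g^F}^2$. By
\eqref{start},
\[
k-\Psi_0(e)\geq\sigma_0\mathbf 1_{K_0}-\Lambda^2r^2/(72T).
\]

Run the iteration of Subsection \ref{s2.6}, and call the resulting map $f_1$.
By (3), the last sum in \eqref{iterate} is nonnegative. Then apply Proposition
\ref{step}(i) with the sizes $2\tau,4\tau,\dots,T$, whose sum is less than
$2T$. Doubling is allowed because a step of size $\tau'$ ends with
$\tau'e\leq2N$. We reach a state $(g,\delta,f_2)$ with $e\leq2N/T$ and
\[
k\geq\sigma_0\mathbf 1_{K_0}+\mu\kappa\dist(f,f_1)^2
+\frac{\Lambda^2}{8T}\dist(f_1,f_2)^2-\frac{\Lambda^2r^2}{72T}.
\]

Let $K_1=f_2^{-1}(\overline B_r)$. At a point of $K_1\setminus K_0$, one of the
two distances is at least $r$, by \eqref{ball}. So (4) gives
\begin{equation}\label{final}
k\geq\frac{\Lambda^2r^2}{9T},\qquad e\leq\frac{2N}T\qquad\text{on }K_1 .
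\end{equation}

The initial form $\omega$ has compact support. By induction and Lemma
\ref{fields}(c), the function $v$ decays at each step. Thus the paths $u_{sv}$,
$0\leq s\leq1$, form a homotopy from $f|_U$ to $f_2$ whose displacement tends
to $0$ as $\varrho\to0$. By \eqref{ball}, this homotopy is proper over
$B_{2r}$. Hence $K_1$ is compact, and $f_2$ has degree $\deg(f)$ over $B_r$.

\subsection{Completion of the proof}
We need the following result.

\begin{thm}[Gromov {\cite[\S2]{G18}}]\label{band}
Let $X$ be a compact oriented Riemannian $d$-manifold with
$\partial X=\partial_-\sqcup\partial_+$ and scalar curvature at least
$\sigma>0$. Suppose there is a map $X\to\mathbb T^{d-1}\times[-1,1]$ of
non-zero degree sending $\partial_\pm$ to $\mathbb T^{d-1}\times\{\pm1\}$. Then
$\dist(\partial_-,\partial_+)\leq2\pi/\sqrt\sigma$.
\end{thm}

We use this for large $d$, where the proof in \cite{G18} relies on Schoen and
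Yau \cite{SY17}. For recent proofs of width inequalities in all dimensions, see
\cite{BZ} and \cite[Theorem A.4]{J}.

Approximate $(g,\delta,f_2)$ near $K_1$ by smooth data, and call the new map
$\hat f$. Apply Theorem \ref{transfer} to the smoothed metric and weight, with
$\eta$ small. By \eqref{final}, we get $(G,Y)$ such that on $K_1$
\[
k(G,Y)\geq\frac{\Lambda^2r^2}{10T},\qquad|\dd\hat f|^2_G\leq\frac{3N}T .
\]
Here $\dd\hat f$ is the full differential. We may assume that
$\hat f(\partial K_1)$ misses $\overline B_{r/2}$, and that $\hat f|_{K_1}$ has
degree $\deg(f)$ over $B_{r/2}$.

For generic $s\in(1,2)$, the set
$K_1\cap\hat f^{-1}(\mathbb T^{n-1}\times[-s,s])$ is a compact manifold with
boundary. Let $X$ be a component on which $\hat f$ has non-zero degree. The
distance between $\partial_-X$ and $\partial_+X$ is at least $w\sqrt{T/(3N)}$.

Let $\phi>0$ be the first Dirichlet eigenfunction of $-4\Delta_G+k_G$ on a
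slightly larger connected domain in $K_1$. By \eqref{spectral}, its eigenvalue
is at least $\Lambda^2r^2/(10T)$. The metric $G+\phi^{4/j}g_{\rm flat}$ on
$X\times\mathbb T^j$ has scalar curvature
\[
k_G-\frac{4\Delta_G\phi}\phi-\frac4j|\dd\log\phi|^2 ,
\]
which is at least $\Lambda^2r^2/(11T)$ for large $j$. Theorem \ref{band} gives
\[
w\sqrt{\frac T{3N}}\leq\frac{2\pi\sqrt{11T}}{\Lambda r}.
\]
This contradicts the choice of $\Lambda$ in (1), and proves case (i).

\section{Proof of Theorem \ref{main}: the spin case}\label{s5}

For case (ii) we combine Theorem \ref{transfer} with Zhang's deformation of the
Dirac operator \cite{Z20}. By Subsection \ref{s4.1}, we have a compact set
$K_0$, a ball $B$, a weight $y_0$ and $\sigma_0>0$ with the following
properties, which are all that we shall use about $f$:
\begin{itemize}
\item $\dd f|_F=0$ outside $K_0$, $f^{-1}(\overline B)\subseteq K_0$, and $f$
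has non-zero degree over $B$;
\item $k(g^F,y_0)\geq0$ on $M$, and $k(g^F,y_0)\geq Q_f+\sigma_0$ on $K_0$.
\end{itemize}

Passing to a double covering, we may assume that $F$ and $\nu$ are oriented. We
may also assume that $n$ is even. Otherwise, replace $M$ by $M\times\mathbb R$,
with $\mathbb R$ transverse to the leaves, replace $K_0$ by $K_0\times[-1,1]$,
and replace $f$ by $(f\cos\vartheta(t),\sin\vartheta(t))$. Here $\vartheta$ is
smooth and monotone, and equals $\pm\pi/2$ for $\pm t\geq1$. The two properties
persist.

Choose a vector field $Z$ on $S^n(1)$ with $|Z|=1$ outside $B$. Let $\ve>0$ be
small. By completeness there is $\varrho\in C_c^\infty(M,[0,1])$, equal to $1$
near $K_0$, with $|\dd\varrho|\leq\ve/4$. Let $X$ be a compact smooth domain
containing $\supp(\varrho)$ in its interior, and apply Theorem \ref{transfer}
with $K=X$.

Let $\widehat X$ be the double of $X$. Extend $\nu$ by reflection and $\varrho$
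by zero. Extend $G$, $Y$ and the connection on $\nu$ arbitrarily. Since
$S^n(1)\setminus\overline B$ is contractible, we can extend $f$ so that the
second half of $\widehat X$ is mapped outside $B$. Then
$f:\widehat X\to S^n(1)$ has non-zero degree.

The universal covering of $M$ induces a $\pi_1(M)$-covering of $\widehat X$. If
the pull-back of $TM$ is spin, let $\mathcal S=S(T\widehat X)$ on this
covering. If the pull-back of $F$ is spin, then so is that of $TM\oplus\nu$,
and we let $\mathcal S=S(T\widehat X)\otimes S(\nu)$, with $S(\nu)$ ungraded.
The spin structure on the universal covering is unique, so $\pi_1(M)$ acts
projectively on $\mathcal S$.

Let $D$ be the Dirac operator on $\mathcal S\widehat\otimes f^*S(TS^n(1))$. Let
$\Phi=f^*(\sqrt{-1}\,c(Z))$, an odd self-adjoint endomorphism. For $0<s\leq1$
put $\phi=\ve/(\varrho+s)$. The $L^2$-index theorem \cite{At} holds for
projective actions as well \cite[\S2.3]{G91}, and computes the $L^2$-index by
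the Atiyah--Singer integral over $\widehat X$. The graded Chern character of
$S(TS^n(1))$ has top degree and integral $\pm2$. So the $L^2$-index of
$D+\phi\Phi$ is a non-zero multiple of $\deg(f)$.

On the other hand, let $\mu_1,\dots,\mu_n$ be the singular values of $\dd f$
with respect to $G$. We use the Lichnerowicz formula, Llarull's computation of
the twisting curvature \cite{Ll}, Kato's inequality and \eqref{spectral}. For
compactly supported sections $\psi$ they give
$\|(D+\phi\Phi)\psi\|^2\geq\int P|\psi|^2$, where
\[
P=\tfrac14k(G,Y)-C|R^\nu|_G-\tfrac14\sum_{i\neq j}\mu_i\mu_j
+\phi^2|Z\circ f|^2-|\dd\phi|_G|Z\circ f|-C\phi|\dd f|_G
\]
and $C$ depends only on $n$ and $Z$. Below, $o(1)$ refers to $\eta\to0$ and is
uniform in $s$.
\begin{itemize}
\item On $K_0$ we have $\sum_{i\neq j}\mu_i\mu_j\leq Q_f+o(1)$, $\dd\phi=0$ and
$\phi\leq\ve$. Hence $P\geq\sigma_0/4-C\ve\sup_{K_0}|\dd f|-o(1)$.
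\item On $X\setminus K_0$ we have $|Z\circ f|=1$, $|\dd f|_G=o(1)$,
$\phi\geq\ve/2$ and $|\dd\phi|_G\leq\phi^2/2$. Hence
$P\geq\phi^2/2-o(1)(1+\phi)$.
\item On the second half, $|Z\circ f|=1$ and $\phi=\ve/s$. Hence $P\to\infty$
uniformly as $s\to0$.
\end{itemize}
Choosing first $\ve$, then $\eta$, then $s$ small, we get $P>0$ on
$\widehat X$. The covering is complete, so $D+\phi\Phi$ has no $L^2$-kernel.
This contradicts the non-vanishing of its index, and completes the proof of
Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{At} M.~F. Atiyah, Elliptic operators, discrete groups and von Neumann
algebras, Ast\'erisque \textbf{32--33} (1976), 43--72.

\bibitem{BZ} Y.~Bi and J.~Zhu, Positive scalar curvature obstructions via
singular dimension descent, arXiv:2606.20528.

\bibitem{CS} H.~Chen and G.~Su, Positive scalar curvature on foliations: long
neck problem, arXiv:2610.10344.

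\bibitem{Co} A.~Connes, Cyclic cohomology and the transverse fundamental class
of a foliation, in: Geometric methods in operator algebras (Kyoto, 1983),
Longman, 1986, 52--144.

\bibitem{Cor} K.~Corlette, Flat $G$-bundles with canonical metrics,
J. Differential Geom. \textbf{28} (1988), 361--382.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, Elliptic partial differential
equations of second order, 2nd ed., Springer, 1983.

\bibitem{G91} M.~Gromov, K\"ahler hyperbolicity and $L_2$-Hodge theory,
J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{G96} M.~Gromov, Positive curvature, macroscopic dimension, spectral
gaps and higher signatures, in: Functional analysis on the eve of the 21st
century, Vol.~II, Birkh\"auser, 1996, 1--213.

\bibitem{G18} M.~Gromov, Metric inequalities with scalar curvature,
Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{G4} M.~Gromov, Four lectures on scalar curvature, arXiv:1908.10612v4.

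\bibitem{J} R.~Jia, The Schoen--Yau--Schick obstruction in all dimensions,
arXiv:2611.24429.

\bibitem{Li} B.~List, Evolution of an extended Ricci flow system,
Comm. Anal. Geom. \textbf{16} (2008), 1007--1048.

\bibitem{Ll} M.~Llarull, Sharp estimates and the Dirac operator,
Math. Ann. \textbf{310} (1998), 55--71.

\bibitem{MS} C.~C. Moore and C.~Schochet, Global analysis on foliated spaces,
Springer, 1988.

\bibitem{Mu} R.~M\"uller, Ricci flow coupled with harmonic map flow,
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{45} (2012), 101--142.

\bibitem{OA} OpenAI, Positive scalar curvature forces rational inessentiality,
preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{P} G.~Perelman, The entropy formula for the Ricci flow and its
geometric applications, arXiv:math/0211159.

\bibitem{SY81} R.~Schoen and S.-T. Yau, Proof of the positive mass theorem.~II,
Comm. Math. Phys. \textbf{79} (1981), 231--260.

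\bibitem{SY17} R.~Schoen and S.-T. Yau, Positive scalar curvature and minimal
hypersurface singularities, Surv. Differ. Geom. \textbf{24} (2022), 441--480.

\bibitem{Su} G.~Su, Lower bounds of Lipschitz constants on foliations,
Math. Z. \textbf{293} (2019), 417--423.

\bibitem{SWZ} G.~Su, X.~Wang and W.~Zhang, Nonnegative scalar curvature and
area decreasing maps on complete foliated manifolds, arXiv:2104.03472.

\bibitem{SYi} G.~Su and Z.~Yi, Leafwise positive scalar curvature and the
Rosenberg index, arXiv:2502.02325.

\bibitem{WWXZ} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, Scalar-mean rigidity
theorem and Llarull's theorem for nonspin manifolds, arXiv:2609.15907.

\bibitem{WZ} Z.~Wang and J.~Zhu, Uniform positive scalar curvature from
supercritical quadratic decay, arXiv:2610.05933.

\bibitem{Z17} W.~Zhang, Positive scalar curvature on foliations,
Ann. of Math. (2) \textbf{185} (2017), 1035--1068.

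\bibitem{Z20} W.~Zhang, Nonnegative scalar curvature and area decreasing maps,
SIGMA \textbf{16} (2020), Paper No.~033.

\end{thebibliography}
\end{document}
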